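\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\G}{\Gamma}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\LL}{\mathcal{L}}

\title{\bf Lines in primitive association schemes and a characterization of the Cameron sandwiches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In this paper we show that a primitive coherent configuration of rank at most $r$ on $n$ vertices, with a non-trivial automorphism that moves fewer than $\gamma_r n$ vertices, lies between a tensor power of a Johnson scheme and the corresponding Cameron scheme. Here $\gamma_r>0$ depends only on $r$. This is the bounded rank case of Babai's motion conjecture, in the form given to it by Eberhard. The proof rests on a Neumaier-type theorem for any number of classes: either all relations are pseudo-random, or the vertices are sets of bounded size whose intersection sizes are determined by the relations. We also show that a graph with fixed smallest eigenvalue in a large primitive configuration of bounded rank is the point graph of a partial linear space with that eigenvalue as minus the number of lines per point.
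\end{abstract}
\centerline{{\bf Mathematics Subject Classification:} 05E30, 05C50, 05E18, 20B15}

\section{Introduction}\label{sec1}
Our terminology is explained in Section \ref{sec2}. Background on association schemes can be found in \cite{BCN89}.\\

Let $\ell,d\geq1$ and $m>2\ell$ be integers, and let $V$ be the set of $d$-tuples of $\ell$-subsets of an $m$-set. To a pair $(x,y)\in V\times V$ we attach the vector $(|x_1\cap y_1|,\ldots,|x_d\cap y_d|)$. Following Eberhard \cite{Eb23}, we call a coherent configuration on $V$ a \emph{Cameron sandwich} if pairs with the same vector lie in the same relation, and pairs in the same relation have the same vector up to the order of its entries. The scheme of the square grid ($\ell=1$, $d=2$), the Hamming schemes and the Johnson schemes are examples. A transposition of the $m$-set, applied in one coordinate, is an automorphism that moves at most a fraction $2\ell/m$ of the vertices. Our main result says that, in bounded rank, nothing else has such automorphisms.

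\begin{theorem}\label{main-result}
For every integer $r\geq2$ there is a constant $\gamma_r>0$ with the following property. Let $\X$ be a primitive coherent configuration of rank at most $r$ on $n$ vertices. If some non-identity automorphism of $\X$ moves fewer than $\gamma_r n$ vertices, then $\X$ is isomorphic to a Cameron sandwich.
\end{theorem}

Babai conjectured such a statement with the Cameron schemes, the orbital configurations of primitive groups between $A_m^d$ and $S_m\wr S_d$, as the only exceptions (see \cite{Ki3}). He proved it for strongly regular graphs \cite{Ba14}. Kivva proved it for distance-regular graphs of bounded diameter \cite{Ki1,Ki2} and for rank $4$ \cite{Ki3}. Eberhard \cite{Eb23} then found further exceptions of rank $28$ and proposed the sandwiches as the correct list. To our knowledge the problem was open for every rank $r\geq5$.

Applied to orbital configurations, Theorem \ref{main-result} shows that a primitive permutation group of degree $n$, rank at most $r$ and minimal degree less than $\gamma_rn$ is a subgroup of some $S_m\wr S_d$ in its action on $V$. This was known through the classification of finite simple groups \cite{LS91}, which we do not use.\\

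Our starting point is the paper of Hayat, Koolen and Riaz \cite{HKR19}. They recognized the clique extensions of the square grid by constructing large cliques, called lines. With three-class association schemes in mind, they also asked for an analogue of Neumaier's theorem \cite{Ne79}, which states that all but finitely many primitive strongly regular graphs with a given smallest eigenvalue are Steiner graphs or Latin square graphs. Their conjecture on co-edge-regular graphs with four eigenvalues turned out to be false \cite{GK25}; see also \cite{DGK26}. The next two theorems show that in the primitive case the geometric part of Neumaier's theorem survives for any number of classes. The first one needs no bound on the smallest eigenvalue, and its proof is the first step towards Theorem \ref{main-result}.

\begin{theorem}\label{dichotomy}
For every $r\geq2$ and $\varepsilon>0$ there is a constant $K$ such that every primitive coherent configuration of rank at most $r$ on $n\geq K$ vertices satisfies one of the following.
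\begin{itemize}
\item[\emph{(i)}] For each non-diagonal relation, with adjacency matrix $A_i$ and valency $n_i$, we have $\|A_i-\frac{n_i}{n}J\|\leq\varepsilon n_i$.
\item[\emph{(ii)}] The vertices can be identified with distinct $k$-subsets of a set $\LL$, where $2\leq k\leq K$, so that $|x\cap y|$ depends only on the relation containing $(x,y)$. Moreover, for some $N$, every element of $\LL$ lies in at least $N$ and at most $\min\{KN,\varepsilon n\}$ vertices, and any two elements lie together in at most $\varepsilon N$ vertices.
\end{itemize}
\end{theorem}

\begin{theorem}\label{geometric}
For all integers $r\geq2$ and $t\geq1$ there is a constant $K$ with the following property. Let $\G$ be a graph in a primitive coherent configuration of rank at most $r$ on at least $K$ vertices. If $\theta_{\min}(\G)\geq-t$, then $\G$ has a family of cliques such that every edge lies in exactly one of them and every vertex lies in exactly $-\theta_{\min}(\G)$ of them.
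\end{theorem}

For distance-regular graphs, a result of the kind of Theorem \ref{geometric} is due to Koolen and Bang \cite{KB10}. Our construction of lines is the argument of Bose and Laskar \cite{BL67}, as developed by Metsch \cite{Me91} and used in \cite{HKR19}. Sun and Wilmes \cite{SW15} used this argument to find clique geometries in primitive coherent configurations. Bounding the number of moved vertices by means of expansion is an idea of Babai \cite{Ba14}. The new ingredient is the choice of the graph in which we look for lines. We work at the \emph{largest} valency at which a relation fails to be pseudo-random. This choice makes the lines behave independently, so that an automorphism with small support changes exactly one of the lines through a typical moved vertex.\\

Our proofs use compactness and give no explicit constants. They do not settle the form of the conjecture of Babai and Eberhard in which the rank is unbounded.

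\begin{conjecture}[cf.~\cite{Eb23,Ki3}]
The constant $\gamma_r$ in Theorem \ref{main-result} can be chosen independently of $r$.
\end{conjecture}

\section{Preliminaries}\label{sec2}

\subsection{Definitions}
A (homogeneous) \emph{coherent configuration} $\X$ of \emph{rank} $r$ on a set $V$ of $n$ \emph{vertices} is a partition of $V\times V$ into non-empty relations $R_0,\ldots,R_{r-1}$ with the following properties. The relation $R_0$ is the diagonal, the transpose of each $R_i$ is a relation $R_{i^*}$, and for $(x,y)\in R_h$ the number $p^h_{ij}$ of vertices $z$ with $(x,z)\in R_i$ and $(z,y)\in R_j$ depends only on $h,i,j$. If all relations are symmetric, then $\X$ is an \emph{association scheme} with $r-1$ classes.

If $(x,y)\in R_i$, we call $i$ the \emph{color} of $(x,y)$ and write $\rho(x,y)=i$. The set $R_i(x)=\{y\mid \rho(x,y)=i\}$ has a constant size $n_i=n_{i^*}$, the \emph{valency}. The adjacency matrices $A_i$ of the relations span an algebra that contains the all-ones matrix $J$. An \emph{automorphism} is a permutation of $V$ that preserves all colors. We say that a function on $V\times V$ is \emph{determined} if its value depends only on the color. A \emph{graph in $\X$} is an undirected graph on $V$ whose adjacency relation is a non-empty union of relations $R_i$ with $i\neq0$.

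We call $\X$ \emph{primitive} if each digraph $(V,R_i)$ with $i\neq0$ is connected. These digraphs are regular, so they are then strongly connected. Directed distance is determined, so their diameter is less than $r$. In particular,
\begin{equation}\label{valency}
n\leq r\,n_i^{r-1}\qquad(i\neq0).
\end{equation}
In a primitive configuration, an equivalence relation that is a union of relations is $R_0$ or $V\times V$.

\subsection{Sequences of configurations}
We prove all three theorems by contradiction, starting from a sequence of counterexamples. So from now on $\X$ runs through a sequence of primitive coherent configurations of bounded rank with $n\to\infty$. The symbols $O$, $o$, $\Omega$ and $\Theta$ refer to this sequence and are uniform in the vertices involved. All statements are meant for sufficiently late terms. By (\ref{valency}), $n_i\to\infty$ for $i\neq0$.

Put $W_i=A_i/n_i$, and let $\|\cdot\|$ be the operator norm. After passing to a subsequence we may assume that $r$ and the map $i\mapsto i^*$ are fixed, that each number $p^h_{ij}$ is constant or tends to infinity, that the ratio of any two non-zero ones has a limit in $[0,\infty]$, and that each $\|W_i-J/n\|$ converges. Whenever we choose a color or a bounded integer, we pass to a subsequence on which the choice is constant.

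A color $i\neq0$ is \emph{mixing} if $\|W_i-J/n\|\to0$. In that case the characteristic vector $\chi_T$ of any non-empty set $T$ of $o(n)$ vertices satisfies
\begin{equation}\label{mixing}
\chi_T^{\top}W_i\chi_T\leq\frac{|T|^2}{n}+\|W_i-J/n\|\,|T|=o(|T|).
\end{equation}

\begin{lemma}\label{dense}
If $n_i=\Omega(n)$, then $i$ is mixing.
\end{lemma}
\begin{proof}
Suppose not. The positive semidefinite matrix $W_i^{\top}W_i-J/n$ has trace at most $n/n_i=O(1)$, and its largest eigenvalue is $\Omega(1)$. So this eigenvalue has multiplicity $f=O(1)$. The projection $E$ onto its eigenspace lies in the span of the $A_j$ and satisfies $EJ=0$. Having equal columns in $E$ is a determined equivalence relation, and it is not $V\times V$. Hence the columns of $E$ are $n$ distinct vectors of equal length in an $f$-dimensional space, with at most $r-1$ inner products between distinct vectors. Such a set has at most $\binom{f+r-1}{r-1}$ elements \cite{DGS77}, a contradiction.
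\end{proof}

The next lemma is a variant of an argument in \cite{Ba81}.

\begin{lemma}\label{twins}
Let $i,e\neq0$. If $|R_i(x)\setminus R_i(x')|=o(n_i)$ for $(x,x')\in R_e$, then $n_i=(1-o(1))n$.
\end{lemma}
\begin{proof}
As $(V,R_e)$ has diameter less than $r$, we have $|R_i(x)\cap R_i(y)|=(1-o(1))n_i$ for all $x$ and $y$. For fixed $x$, the sum of these numbers over $y$ is $n_i^2$.
\end{proof}

\section{Lines in $\G$}\label{sec3}

In this section we construct lines and prove Theorems \ref{dichotomy} and \ref{geometric}.

\begin{lemma}\label{lines}
Let $\G$ be a graph in $\X$ without an induced $K_{1,s}$, where $s$ is a constant. Suppose that adjacent vertices have at least $\lambda$ common neighbors and that distinct non-adjacent vertices have at most $\mu$, where $1\leq\mu=o(\lambda)$. Call a maximal clique with at least $\lambda/2$ vertices a \emph{line}. Then the following hold.
\begin{itemize}
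\item[\emph{(i)}] Two lines share at most $\mu$ vertices, and each vertex lies on fewer than $s$ lines.
\item[\emph{(ii)}] Two distinct vertices are adjacent if and only if they lie on a common line.
\item[\emph{(iii)}] The number of lines through both $x$ and $y$ is determined. In particular, all vertices lie on the same number of lines.
\end{itemize}
\end{lemma}
\begin{proof}
A vertex outside a maximal clique $C$ is non-adjacent to some vertex of $C$, so it has at most $\mu$ neighbors in $C$. In particular, two lines share at most $\mu$ vertices.

Fix $x$, and let $y_1,\ldots,y_p$ be a coclique of maximum order in the neighborhood $\G(x)$. Then $p<s$, and at most $s^2\mu$ vertices are adjacent to two of the $y_j$. The vertices of $\G(x)$ that are adjacent to $y_j$ and to no other member of the coclique are pairwise adjacent, as $p$ is maximum. There are at least $\lambda-s^2\mu$ of them, so together with $x$ and $y_j$ they lie on a line. These $p$ lines cover all but $O(\mu)$ vertices of $\G(x)$. Any other line through $x$ would have only $O(\mu)$ vertices, which is impossible. This shows (i), and also that all but $O(\mu)$ neighbors of $x$ lie on exactly one line through $x$.

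A line through $x$ that misses $y$ contains at most $\mu$ neighbors of $y$. So the number of common neighbors of $x$ and $y$ is
\[
\lambda_{x,y}=\sum_{C\ni x,y}|C|+O(\mu),
\]
where $C$ runs over lines. This gives (ii). If $C$ is the only line through $x$ and $z$, then $\lambda_{x,z}=|C|+O(\mu)$. Therefore, for all $x$ and $y$, equal or not,
\[
\sum_{z\in\G(x)\cap\G(y)}\frac{1}{\lambda_{x,z}}=|\{C\mid x,y\in C\}|+O(\mu/\lambda).
\]
The left side is determined and the error tends to $0$. This shows (iii).
\end{proof}

\noindent{\bf Proof of Theorem \ref{geometric}.}
Let $\G$ run through a sequence of counterexamples with $n\to\infty$. By interlacing, $\G$ has no induced $K_{1,t^2+1}$. The following claim uses the method of Hoffman \cite{Ho73}; compare \cite{KKY16}.

\begin{claim}\label{mu}
Distinct non-adjacent vertices have $O(1)$ common neighbors.
\end{claim}
\noindent{\bf Proof of Claim \ref{mu}.}
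Suppose that this fails for the pairs of color $j$. Write $A(\G)+tI$ as the Gram matrix of vectors $\hat{x}$, $x\in V$. Fix $x$ and distinct $y_1,\ldots,y_p\in R_j(x)$, where $p$ is the Ramsey number $R(t+1,t^2)$. By Ramsey's theorem there are cliques $Q_i\subseteq\G(x)\cap\G(y_i)$ with $|Q_i|\to\infty$. By its bipartite version we can shrink them, keeping $|Q_i|\to\infty$, so that they are disjoint and any two are joined by all possible edges or by none.

The centroid $f_i$ of the vectors of $Q_i$ satisfies $\|f_i\|=1+o(1)$ and $\langle\hat{x},f_i\rangle=\langle\hat{y}_i,f_i\rangle=1$. Any two centroids are orthogonal or at distance $o(1)$. As $\|\hat{x}\|^2=t$, no $t+1$ of them are pairwise orthogonal. So we may assume that $f_1,\ldots,f_{t^2}$ are within $o(1)$ of $f_1$. Put $u=\hat{x}-f_1$ and $w=\sum_{i\leq t^2}(\hat{y}_i-f_1)$. Then
\[
\|u\|^2=t-1+o(1),\qquad\|w\|^2\leq t^2(t-1)+o(1),\qquad\langle u,w\rangle=-t^2+o(1),
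\]
against the Cauchy--Schwarz inequality.
\qed\\

If the adjacent pairs of some color $j$ had $O(1)$ common neighbors, then $R_j(x)$ would contain a coclique of unbounded order. So Lemma \ref{lines} applies with $\mu=O(1)$ and $\lambda\to\infty$. The pairs of distinct vertices that lie on two common lines form a union of relations of valency $O(1)$. By (\ref{valency}) there are no such pairs. Hence $A(\G)+kI=BB^{\top}$, where $B$ is the vertex-line incidence matrix and $k$ is the number of lines through a vertex. There are at most $2kn/\lambda<n$ lines, so $\theta_{\min}(\G)=-k$. Thus $\G$ is not a counterexample.
\qed\\

Now we drop the bound on the smallest eigenvalue.

\begin{proposition}\label{sets}
Suppose that some color $i\neq0$ is not mixing, and let $N$ be the largest valency of such a color. Then $N=o(n)$, and there is a graph $\G$ in $\X$ of valency $\Theta(N)$ to which Lemma \ref{lines} applies, such that the following hold.
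\begin{itemize}
\item[\emph{(i)}] Every line has $\Theta(N)$ vertices, and two lines share $o(N)$ vertices.
\item[\emph{(ii)}] Every vertex lies on exactly $k$ lines, where $k\geq2$ is a constant, and distinct vertices lie on distinct sets of lines.
\item[\emph{(iii)}] Every color $j\neq0$ with $n_j=\Omega(N)$ that does not belong to $\G$ is mixing.
\end{itemize}
\end{proposition}
\begin{proof}
By Lemma \ref{dense} we have $N=o(n)$. Call a graph in $\X$ \emph{clustered} if its valency is $O(N)$ and any two adjacent vertices have $\Omega(N)$ common neighbors. A union of clustered graphs is clustered.

Let $j\neq0$ be a non-mixing color with $n_j=\Omega(N)$, so that $n_j=\Theta(N)$. We show that $j$ belongs to a clustered graph. We have
\[
W_jW_j^{\top}=\sum_h\pi_hW_h,\qquad\pi_h=\frac{n_hp^h_{jj^*}}{n_j^2}\leq\frac{n_h}{n_j},\qquad\sum_h\pi_h=1.
\]
Since $\|W_jW_j^{\top}-J/n\|=\|W_j-J/n\|^2=\Omega(1)$ and $\pi_0\to0$, there is a non-mixing color $h\neq0$ with $\pi_h=\Omega(1)$. Then $n_h=\Omega(N)$, and $n_h\leq N$ by the choice of $N$. It follows that $p^h_{jj^*}=\Omega(N)$. Counting triangles gives $n_jp^j_{hj}=n_hp^h_{jj^*}$, so also $p^j_{hj}=\Omega(N)$. Hence the graph with colors $j,j^*,h,h^*$ is clustered.

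Let $\G$ be the union of all clustered graphs. It is non-empty, it has valency $\Theta(N)$, and it satisfies (iii). Suppose that the pairs of a color $j\neq0$ have $\Omega(N)$ common neighbors in $\G$. Counting paths of length two gives $n_j=O(N)$. So adding $j$ and $j^*$ to $\G$ gives a clustered graph, and $j$ already belongs to $\G$. Thus distinct non-adjacent vertices have $o(N)$ common neighbors.

If $y_1,\ldots,y_s$ is a coclique in $\G(x)$, then the sets $\G(x)\cap\G(y_i)$ have size $\Omega(N)$, meet pairwise in $o(N)$ vertices, and lie in a set of size $O(N)$. So $s$ is bounded. Now Lemma \ref{lines} applies with $\lambda=\Theta(N)$ and $\mu=o(N)$. This gives (i) and the constant $k$.

Lying on the same $k$ lines is a determined equivalence relation by Lemma \ref{lines}(iii). It is not $V\times V$, as $N=o(n)$, so it is equality. Since a line has more than one vertex, $k\geq2$.
\end{proof}

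In the situation of Proposition \ref{sets}, let $\LL$ be the set of lines. From now on we identify each vertex with the set of lines through it. So a vertex is a $k$-subset of $\LL$, the number $|x\cap y|$ is determined, and $x\cap y\neq\emptyset$ exactly when $x$ and $y$ are equal or adjacent in $\G$. We use the letters $a,b,c$ for lines and write $V_a$ for the set of vertices that contain $a$. Then
\begin{equation}\label{degrees}
|V_a|=\Theta(N),\qquad|V_a\cap V_b|=o(N)\quad(a\neq b).
\end{equation}

\noindent{\bf Proof of Theorem \ref{dichotomy}.}
If the theorem fails for some $r$ and $\varepsilon$, choose a counterexample for each $K=1,2,\ldots$. As (i) fails, some color is not mixing. By Proposition \ref{sets} and (\ref{degrees}), all late terms of a subsequence satisfy (ii), a contradiction.
\qed

\section{An automorphism with small support}\label{sec4}

For the rest of the paper we assume that $r\geq3$ and that $\X$ has an automorphism $g\neq1$ whose set $T$ of moved vertices has size $o(n)$. In this section we turn $g$ into a property of the colors. After that, $g$ is no longer needed.

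\begin{lemma}\label{notmixing}
Some color $i\neq0$ is not mixing.
\end{lemma}
\begin{proof}
Otherwise, by (\ref{mixing}), there is a vertex $x\in T$ with $|R_i(x)\cap T|=o(n_i)$ for all $i\neq0$. A fixed vertex in $R_i(x)$ also lies in $R_i(x^g)$. So Lemma \ref{twins}, with $e=\rho(x,x^g)$, gives $n_i=(1-o(1))n$ for all $i\neq0$. This is impossible for $r\geq3$.
\end{proof}

So Proposition \ref{sets} applies. The automorphism $g$ permutes the lines, and it moves at least one of them. Let $U$ be the set of vertices that contain a moved line. If $a$ is moved, then $V_a\setminus V_{a^g}\subseteq T$. As each vertex contains only $k$ lines, (\ref{degrees}) gives $|U|=O(|T|)=o(n)$.

\begin{lemma}\label{independent}
For every color $i$, including $i=0$, there are only $o(n_i|U|)$ pairs $(x,y)\in R_i$ for which there exist distinct moved lines $a\in x$ and $b\in y$.
\end{lemma}
\begin{proof}
Let $A$ be the adjacency matrix of $\G$. Let $Y$ be obtained from $(A+I)A_i(A+I)$ by replacing the $(z,w)$-entry by $0$ whenever $z\cap w\neq\emptyset$. Then $Y=\sum_jh_jW_j$ with $h_j\geq0$, where $j$ runs over the non-zero colors outside $\G$. The row sums of $Y$ are $O(N^2n_i)$ and its entries are $O(Nn_i)$. Hence $h_j=O(N^2n_i)$ and $h_j=O(Nn_in_j)$.

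If $n_j=o(N)$, then $h_j=o(N^2n_i)$, and we use $\chi_U^{\top}W_j\chi_U\leq|U|$. Otherwise $j$ is mixing by Proposition \ref{sets}(iii), and we use (\ref{mixing}). Together these give
\begin{equation}\label{Ybound}
\chi_U^{\top}Y\chi_U=o(N^2n_i|U|).
\end{equation}
Now let $x,y,a,b$ be as in the statement. By (\ref{degrees}), all but $o(N)$ vertices $z\in V_a$ avoid $b$, and each of these is disjoint from all but $o(N)$ vertices $w\in V_b$. So the pair $(x,y)$ contributes $\Omega(N^2)$ walks $(z,x,y,w)$ to the left side of (\ref{Ybound}). This shows the lemma.
\end{proof}

For $a\in x$ and $b\notin x$ we write $x-a+b$ for the set $(x\setminus\{a\})\cup\{b\}$, and we use $+$ and $-$ for other sets in the same way. Given a color $e$ with $|x\cap x'|=k-1$ for $(x,x')\in R_e$, we put
\[
M(x,a)=\{b\in\LL\setminus x\mid x-a+b\in R_e(x)\}.
\]

\begin{proposition}\label{exchange}
There is a color $e$ with $|x\cap x'|=k-1$ for $(x,x')\in R_e$, such that the following hold.
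\begin{itemize}
\item[\emph{(i)}] Every non-empty set $M(x,a)$ has size $\Omega(n_e)$.
\item[\emph{(ii)}] If $x'=x-a+a'\in R_e(x)$ and $y$ is a vertex with $a,a'\notin y$, then $\rho(x',y)=\rho(x,y)$.
\end{itemize}
\end{proposition}
\begin{proof}
By Lemma \ref{independent} and averaging over $U$, there is a vertex $x_0$ that contains exactly one moved line $a_0$, such that for each $i$ only $o(n_i)$ vertices of $R_i(x_0)$ contain a moved line other than $a_0$. Then $x_0^g=x_0-a_0+a_0^g$. Put $e=\rho(x_0,x_0^g)$.

Call a triple $(x,x',y)$ with $(x,x')\in R_e$ \emph{bad} if
\[
\rho(x',y)\neq\rho(x,y)\qquad\text{and}\qquad|x'\cap y|\geq|x\cap y|.
\]
This depends only on the three colors in the triple. Suppose that $y$ contains no moved line other than $a_0$. If $a_0\notin y$, then $y$ is fixed, so $\rho(x_0^g,y)=\rho(x_0,y)$. If $a_0\in y$, then $a_0^g\notin y$, so $|x_0^g\cap y|<|x_0\cap y|$. In neither case is $(x_0,x_0^g,y)$ bad. Since the relevant counts are sums of numbers $p^h_{ij}$, we obtain the first of the following two statements. The second follows from it by counting the bad triples with $\rho(x,y)=i$ in two ways.
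\begin{itemize}
\item[(a)] For all $(x,x')\in R_e$ and all $i$, the triple $(x,x',y)$ is bad for only $o(n_i)$ vertices $y\in R_i(x)$.
\item[(b)] For all vertices $x$ and $y$, the triple $(x,x',y)$ is bad for only $o(n_e)$ vertices $x'\in R_e(x)$.
\end{itemize}

Let $x'=x-a+a'\in R_e(x)$. The number of $z\in R_e(x)$ with $|z\cap x'|\geq k-1$ is determined. It lies between $|M(x,a)|$ and $|M(x,a)|+k$, because such a $z$ avoids $a$ or contains $a'$. So any two non-empty sets $M(\cdot,\cdot)$ differ in size by at most $k$. One of them has size at least $n_e/k$, and (i) follows.

By (a) with $i=e$, all but $o(n_e)$ elements of $M(x,a)$ lie in $M(x',a')$. Now let $a,a'\notin y$. By (i) and (b) we can choose $b\in M(x,a)\cap M(x',a')$ with $b\notin y$ such that, for $z=x-a+b$, neither $(x,z,y)$ nor $(x',z,y)$ is bad. As $|x\cap y|=|z\cap y|=|x'\cap y|$, we get $\rho(x,y)=\rho(z,y)=\rho(x',y)$. This shows (ii).
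\end{proof}

\section{The neighborhood of a row}\label{sec5}

In this section we determine the local structure of the relation $R_e$. Note that Proposition \ref{exchange}(ii) also gives $\rho(y,x')=\rho(y,x)$, by transposing.

\begin{lemma}\label{rows}
The relation $R_e$ is symmetric, and no set $M(x,a)$ with $a\in x$ is empty. If $x'=x-a+a'\in R_e(x)$, then $M(x',a')=M(x,a)-a'+a$.
\end{lemma}
\begin{proof}
Let $b,b'\in M(x,a)$ be distinct. Proposition \ref{exchange}(ii) gives
\[
\rho(x-a+b,\,x-a+b')=\rho(x,\,x-a+b')=e.
\]
Interchanging $b$ and $b'$ shows that $e=e^*$. We also get $M(x,a)-a'+a\subseteq M(x',a')$, and equality follows by symmetry.

Let $c\in x\cap x'$. By (\ref{degrees}) there is a vertex $y$ with $y\cap(x\cup x')=\{c\}$, and $\rho(x,y)=\rho(x',y)$. So $R_e(x)$ and $R_e(x')$ contain equally many vertices disjoint from $y$, that is, $|M(x,c)\setminus y|=|M(x',c)\setminus y|$. By Proposition \ref{exchange}(i), $M(x,c)$ is empty if and only if $M(x',c)$ is.

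Now suppose that $M(x,c)=\emptyset$ for some $x$ and $c\in x$. Then every $x'\in R_e(x)$ contains $c$ and has $M(x',c)=\emptyset$. As $R_e$ is connected, $V_c=V$. This contradicts $N=o(n)$.
\end{proof}

We call two vertices \emph{$e$-neighbors} if their color is $e$. For $a\in x$, the set $\{x\}\cup\{x-a+b\mid b\in M(x,a)\}$ is called a \emph{row} with \emph{base} $x-a$. By Lemma \ref{rows}, the vertices of a row are pairwise $e$-neighbors, and a vertex lies in exactly one row for each of its $(k-1)$-subsets as base. Any two $e$-neighbors lie in exactly one row. The sizes of the rows tend to infinity.

\begin{lemma}\label{square}
Let $x'=x-a+a'$ be an $e$-neighbor of $x$, and let $c\in x\cap x'$. Then
\[
M(x,c)\setminus\{a'\}=M(x',c)\setminus\{a\}.
\]
\end{lemma}
\begin{proof}
Let $v$ be the row through $x$ and $x'$, and let $D=x-a$ be its base. For each $c\in D$ we define an auxiliary graph $H_c$. Put $\sigma=D-c$. The \emph{nodes} of $H_c$ are the rows whose base contains $\sigma$, and a node with base $\sigma+b$ has \emph{label} $b$. Each vertex of $\X$ containing $\sigma$ lies in exactly two nodes, and we regard it as an edge between them. The graph $H_c$ is simple and its degrees tend to infinity. A node and its neighbors have pairwise distinct labels. We write $[uw]=1$ if the nodes $u$ and $w$ are adjacent, and $[uw]=0$ otherwise.

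The row $v$ is a node with label $c$. Let $P$ be its neighborhood in $H_c$; its elements correspond to the vertices in $v$. If two edges of $H_c$ have four distinct labels at their ends, then their common $e$-neighbors in $\X$ are exactly the edges of $H_c$ that join an end of one to an end of the other. So Proposition \ref{exchange}(ii), applied to two edges at $v$ and a third edge $ww'$, gives the following rule.
\begin{itemize}
\item[($*$)] Let $ww'$ be an edge of $H_c$ with neither end labeled $c$. Then $[uw]+[uw']$ has the same value for all $u\in P$ whose label is not that of $w$ or $w'$.
\end{itemize}

\begin{claim}\label{complete}
The subgraph of $H_c$ induced on $P$ is complete or has no edges.
\end{claim}
\noindent{\bf Proof of Claim \ref{complete}.}
Denote this subgraph by $G_c$, and view it as a graph on the vertices in $v$. By ($*$), for each edge of $G_c$, all other vertices of $G_c$ are adjacent to equally many of its ends. If $G_c$ has a triangle, then the ends of each edge in a triangle are adjacent to all other vertices, and it follows that $G_c$ is complete. If $G_c$ has no triangle but has two edges $uu'$ and $uu''$, then every other vertex is adjacent to exactly one of $u$ and $u'$, so $G_c$ is bipartite. Otherwise $G_c$ is a matching, which is bipartite too.

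Two vertices in $v$ have exactly $p^e_{ee}$ common $e$-neighbors. These are the $|v|-2$ other vertices in $v$, and one further vertex for each $c\in D$ such that the two are adjacent in $G_c$. So all pairs in $v$ are adjacent in the same number of graphs $G_c$. As $|v|>2^{k}$, some pair lies on one side of a chosen bipartition of each bipartite $G_c$. So this number is the number of complete graphs $G_c$, and the bipartite ones have no edges.
\qed

\begin{claim}\label{allornone}
Let $w$ be a node of $H_c$ whose label is not $c$, and let $P_w$ be the set of nodes in $P$ whose label is not that of $w$. Then $w$ is adjacent to all nodes of $P_w$ or to none.
\end{claim}
\noindent{\bf Proof of Claim \ref{allornone}.}
Call a node \emph{mixed} if it violates the claim. By Claim \ref{complete}, no node in $P$ is mixed. Suppose that $w$ is mixed, with a neighbor $u^+\in P_w$ and a non-neighbor $u^-\in P_w$. Let $w'$ be any neighbor of $w$ whose label differs from $c$ and from the labels of $u^+$ and $u^-$. By ($*$) we have $1+[u^+w']=[u^-w']$. So $w'$ is mixed, and the constant in ($*$) is $1$.

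A second neighbor of $w$ in $P$ could serve as $w'$, but it is not mixed. Hence every mixed node has exactly one neighbor in $P$. On the other hand, a node $w'$ as above exists, and ($*$) shows that it is adjacent to all but at most three nodes of $P$. This is a contradiction.
\qed\\

Now let $c\in D$ and $b\in M(x,c)\setminus\{a'\}$. In $H_c$ we have $x=uv$ and $x'=u'v$, where $u$ and $u'$ have labels $a$ and $a'$. The vertex $x-c+b$ is an edge $uw$, where $w$ has label $b$. By Claim \ref{allornone}, $u'w$ is an edge. It is the vertex $x'-c+b$, and it lies in the row $u'$ together with $x'$. So $b\in M(x',c)\setminus\{a\}$. The other inclusion follows by symmetry.
\end{proof}

\begin{lemma}\label{equalordisjoint}
Let $a$ and $c$ be distinct lines in a vertex $x$. Then $M(x,a)$ and $M(x,c)$ are equal or disjoint. If they are equal, then $a\in M(x-a+b,c)$ for every $b\in M(x,a)$.
\end{lemma}
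\begin{proof}
First suppose that the two sets have distinct common elements $b$ and $b'$. Put $\sigma=x-a-c$. By Lemma \ref{square}, $z=\sigma+b+b'$ is an $e$-neighbor of both $x_1=\sigma+b+c$ and $x_2=\sigma+b+a$. So $x_1$ and $x_2$ lie in the row through $z$ with base $\sigma+b$, and $a\in M(x_1,c)$. By Lemma \ref{square}, the set of lines that extend $\sigma+b$ to a vertex of this row is
\[
\{c\}\cup M(x_1,c)=\{a,c\}\cup\big(M(x,c)\setminus\{b\}\big).
\]
In the same way it equals $\{a,c\}\cup(M(x,a)\setminus\{b\})$. Hence $M(x,a)=M(x,c)$. This also shows the last statement, and that distinct sets $M(x,\cdot)$ share at most one element.

For $b\notin x$, let $\psi(b)$ be the number of $c\in x$ with $b\in M(x,c)$. Fix $b\in M(x,a)$. Starting from $x-a+b$, we replace the $k-1$ lines of $x-a$ one at a time by lines outside $x$, passing to an $e$-neighbor at each step. We arrive at a vertex $y$ with $b\in y$ and $x\cap y=\emptyset$. By Lemmas \ref{rows} and \ref{square}, $M(y,b)$ contains all but at most $k$ elements of $M(x,a)$. So we can choose $b'\in M(y,b)\cap M(x,a)$ that lies in no set $M(x,c)$ different from $M(x,a)$.

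By Proposition \ref{exchange}(ii), $\rho(x,y)=\rho(x,y-b+b')$. The number of $e$-neighbors of $x$ that meet $y$ is $\sum_{b''\in y}\psi(b'')$, and likewise for $y-b+b'$. Therefore
\[
\psi(b)=\psi(b')=|\{c\in x\mid M(x,c)=M(x,a)\}|.
\]
So $b$ lies in no set $M(x,c)$ different from $M(x,a)$. This shows the lemma.
\end{proof}

\section{Proof of the main result}\label{sec6}

\noindent{\bf Proof of Theorem \ref{main-result}.}
Suppose that the theorem fails for some $r$. Then there is a sequence of counterexamples of bounded rank with automorphisms $g\neq1$ that move $o(n)$ vertices. In particular $n\to\infty$. A configuration of rank $2$ with $n\geq3$ is a Cameron sandwich with $\ell=d=1$. So the rank is at least $3$, and Sections \ref{sec4} and \ref{sec5} apply. We show in three claims that $\X$ is a Cameron sandwich.

\begin{claim}\label{product}
There is a partition of $\LL$ into sets $\LL_1,\ldots,\LL_d$ of the same size $m$, and an integer $\ell$, such that $V$ consists of all subsets of $\LL$ with exactly $\ell$ elements in each $\LL_i$. Two vertices are $e$-neighbors if and only if they share $k-1$ lines.
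\end{claim}
\noindent{\bf Proof of Claim \ref{product}.}
For $a\in x$ put
\[
Z(x,a)=M(x,a)\cup\{c\in x\mid M(x,c)=M(x,a)\}.
\]
By Lemma \ref{equalordisjoint}, for fixed $x$ any two of these sets are equal or disjoint.

Let $x'=x-a+a'$ be an $e$-neighbor of $x$, and let $\tau$ be the transposition $(a\;a')$ of $\LL$. Let $c\in x\cap x'$. If $a'\in M(x,c)$, then $a\in M(x',c)$ by Lemma \ref{equalordisjoint}, and the converse holds by symmetry. Together with Lemmas \ref{rows} and \ref{square}, this gives $M(x',\tau c)=\tau M(x,c)$ for all $c\in x$. Hence $Z(x',\tau c)=\tau Z(x,c)$. But $Z(x,c)$ contains both or neither of $a$ and $a'$, so $Z(x',\tau c)=Z(x,c)$.

As $R_e$ is connected, the distinct sets $Z(x,a)$ form a partition $\LL_1,\ldots,\LL_d$ of $\LL$ that does not depend on $x$, and neither do the numbers $\ell_i=|x\cap\LL_i|$. For $a\in x\cap\LL_i$ we have $M(x,a)=\LL_i\setminus x$. So $V$ consists of all sets with $\ell_i$ elements in each $\LL_i$, and $R_e$ is as stated.

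Two $e$-neighbors $x$ and $x'=x-a+a'$ with $a\in\LL_i$ have $|\LL_i|-2$ common $e$-neighbors. So all $\LL_i$ have the same size $m$. The number of vertices that meet $x$ but not $x'$ is also independent of $i$. By (\ref{degrees}) it equals $(1+o(1))|V_a|=(1+o(1))\ell_in/m$. The $\ell_i$ are bounded integers, so they are all equal.
\qed\\

Since $k=\ell d$ is constant and $n\to\infty$, we have $m\to\infty$.

\begin{claim}\label{lower}
The color $\rho(x,y)$ depends only on the vector $(|x\cap y\cap\LL_i|)_{i=1}^d$.
\end{claim}
\noindent{\bf Proof of Claim \ref{lower}.}
By Proposition \ref{exchange}(ii), the color of $(x,y)$ does not change when a line that lies in only one of $x$ and $y$ is replaced by a line from the same part $\LL_i$ that lies in neither. As $m$ is large, such replacements connect any two pairs with the same intersection. So $\rho(x,y)=\varphi(x\cap y)$ for some function $\varphi$.

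It remains to show that $\varphi(\sigma+a)=\varphi(\sigma+a')$ whenever $\sigma+a$ is contained in a vertex and $a,a'\notin\sigma$ are distinct lines in the same part. Choose a vertex $x\supseteq\sigma+a$ with $a'\notin x$, put $x'=x-a+a'$, and choose a vertex $y$ with $y\cap(x\cup x')=\sigma$. Then $\rho(x,y)=\rho(x',y)$. Put $j=\varphi(\sigma+a)$. For $c\in\LL_i$ put $\omega(c)=\ell-|\sigma\cap\LL_i|$. The number of $e$-neighbors $z$ of $y$ with $\rho(x,z)=j$ is
\[
\sum_{c\in x\setminus\sigma,\ \varphi(\sigma+c)=j}\omega(c),
\]
since such a $z$ satisfies $|x\cap z|=|\sigma|+1$. The corresponding sum for $x'$ has the same value. The two sums differ only in the terms for $a$ and $a'$, and $\omega(a)=\omega(a')>0$. Hence $\varphi(\sigma+a')=j$.
\qed

\begin{claim}\label{upper}
The multiset of the numbers $\delta_i(x,y)=\ell-|x\cap y\cap\LL_i|$ is determined.
\end{claim}
\noindent{\bf Proof of Claim \ref{upper}.}
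The number of $e$-neighbors $z$ of $x$ with $|z\cap y|>|x\cap y|$ is $q(x,y)=\sum_i\delta_i(x,y)^2$. So $q$ is determined. For $j\geq1$, the number of these $z$ with $q(z,y)=q(x,y)-2j+1$ is then determined as well. This number is $j^2$ times the number of indices $i$ with $\delta_i(x,y)=j$. So the multiplicity of each $j\geq1$ is determined, and hence also that of $0$.
\qed\\

By Claims \ref{product}, \ref{lower} and \ref{upper}, $\X$ is isomorphic to a Cameron sandwich. This contradicts the choice of the sequence and completes the proof.
\qed

\end{document}
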